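\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Leb}{\mathrm{Leb}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Space-filling Weierstrass curves]{The sharp threshold for space-filling Weierstrass curves}
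\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $b\ge2$ be an integer and $0<\lambda<1$. We show that the lacunary series $\sum\lambda^nz^{b^n}$ maps the unit circle onto a set with nonempty interior if and only if $\lambda>b^{-1/2}$. More generally, consider a non-degenerate Weierstrass-type curve $\sum\lambda^n\phi(b^nx)$ in $\RR^m$, with $\phi$ periodic and real analytic and $\lambda>1/b$. If $b\lambda^m>1$, its occupation measure has a H\"older continuous density, and this remains true after adding any Lipschitz function. If $b\lambda^m\le1$, the curve has zero volume. We also determine the Hausdorff measure class of the level sets over an open set of values.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Given a continuous curve in $\RR^m$, one would like to know whether it covers an open set. A curve which is H\"older of exponent greater than $1/m$ cannot do so. Below this exponent, space-filling curves are easy to build by hand. It is much harder to decide the question for a curve given by a formula. Knowing the dimension of the image does not settle it, and neither does positivity of its volume, because one has to reach every point of a ball. In this paper, we decide it for curves of Weierstrass type with integer frequency ratio, in every dimension.

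\subsection{Motivation and main results}

Salem and Zygmund \cite{SZ} discovered that the boundary values of a lacunary power series can form a Peano curve. The subject was developed by Kahane, Weiss and Weiss \cite{KWW}, and by Belov \cite{Belov}, who reached every H\"older exponent below $1/2$ by using sufficiently large gaps. The basic example is the complex Weierstrass function
\[
f_{\lambda,b}(z)=\sum_{n\ge0}\lambda^nz^{b^n},\qquad |z|=1,
\]
where $b\geq 2$ is an integer and $0<\lambda<1$. For this function, Bara\'nski proved the following.

\begin{theorem*}[\cite{Bar}]
If $\lambda$ is sufficiently close to $1$, the image of the unit circle under $f_{\lambda,b}$ has nonempty interior.
\end{theorem*}

For $\lambda>1/b$, the function is H\"older of exponent $H=\log(1/\lambda)/\log b$. Hence the image has zero area when $\lambda<b^{-1/2}$. The question is what happens between these two ranges. Our results give a complete answer.

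\begin{cor}\label{cor:main}
Let $b\ge2$ be an integer. If $b^{-1/2}<\lambda<1$, then $f_{\lambda,b}$ maps every arc of the unit circle onto a set containing a disc. If $0<\lambda\le b^{-1/2}$, the image of the circle has zero area.
\end{cor}

To state the general result, fix an integer $b\ge2$, a number $\lambda\in(1/b,1)$ and a real analytic $\ZZ$-periodic function $\phi\colon\RR\to\RR^m$. Put
\[
W(x)=\sum_{n\ge0}\lambda^n\phi(b^nx).
\]
We call $W$ \emph{non-degenerate} if $\langle e,W\rangle$ is not Lipschitz for any $e\in\RR^m\setminus\{0\}$. The \emph{occupation measure} of a function $f\colon[0,1]\to\RR^m$ is $f_*\Leb$. Its density, when it exists, is also called the local time of $f$; see \cite{GH}.

\begin{ltheorem}\label{thm:A}
Suppose that $W$ is non-degenerate and $b\lambda^m>1$. Then, for every Lipschitz function $h\colon[0,1]\to\RR^m$,
\begin{enumerate}
\item the occupation measure of $W+h$ has a H\"older continuous density on $\RR^m$, and
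\item $W+h$ maps every nondegenerate subinterval of $[0,1]$ onto a set with nonempty interior.
\end{enumerate}
\end{ltheorem}

No parameter is assumed to be typical, and $\lambda$ is subject to no arithmetic condition. Continuity of the density also tells us how often a value is taken.

\begin{cor}\label{cor:level}
In the setting of Theorem \ref{thm:A}, every level set of $W+h$ has finite $(1-mH)$-dimensional Hausdorff measure. This measure is positive for every value at which the density is positive.
\end{cor}

\subsection{The critical case}

When $b\lambda^m=1$, the H\"older exponent is $1/m$, as for Hilbert's curve, so regularity alone gives no obstruction. Nevertheless, the hypothesis of Theorem \ref{thm:A} cannot be relaxed.

\begin{ltheorem}\label{thm:B}
Suppose that $W$ is non-degenerate and $b\lambda^m\le1$. Then $(W+h)([0,1])$ has Lebesgue measure zero for every Lipschitz function $h$.
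\end{ltheorem}

\subsection{Examples}\label{ss:examples}

Let $k_1,\dots,k_p$ be distinct positive integers, none divisible by $b$, and let
\[
\phi(x)=(e^{2\pi ik_1x},\dots,e^{2\pi ik_px})\in\CC^p=\RR^{2p}.
\]
The frequencies $k_qb^n$ are distinct. So, for each $e\ne0$, there are $q$ and $c>0$ such that the Fourier coefficient of $\langle e,W\rangle$ at $k_qb^n$ has modulus $c\lambda^n$ for all $n$. As $\lambda b>1$, the function $W$ is non-degenerate. It fills an open subset of $\CC^p$ exactly when $\lambda>b^{-1/(2p)}$.

The case $p=k_1=1$ gives Corollary \ref{cor:main} for $\lambda>1/b$. For $\lambda\le1/b$ the curve is H\"older of every exponent below $1$, and there is nothing to prove.

\begin{remark}
The proof uses that $b$ is an integer. It gives no useful value for the H\"older exponent of the density.
\end{remark}

\subsection{Relation with other works}

Much of the recent work on Weierstrass functions concerns the dimension of the graph. We mention Bara\'nski, B\'ar\'any and Romanowska \cite{BBR}, Shen \cite{Shen}, and Ren and Shen \cite{RS,RS2}, who computed it for all analytic $\phi$, including vector-valued ones. We use the same renormalization as these papers. On a $b$-adic interval, $W$ is a rescaled copy of $W+\Phi_\omega$, where the analytic function $\Phi_\omega$ depends on the digits $\omega$ of the interval.

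Two published theorems enter the proof. The first is the dichotomy of Ren and Shen \cite{RS}, by which $\Phi_\omega$ determines $\omega$. The second is Shmerkin's inverse theorem for convolutions \cite{Shm}, where it was used, among other things, to bound all slices of certain self-similar sets. We use it through a flattening lemma of the kind found in \cite{RoS,Kha}.

The derivatives $\Phi'_\omega$ play the role of unstable directions. Obtaining $L^2$ bounds from the variation of such directions is the transversality method of Tsujii \cite{Tsu01,Tsu05}. As in the work of Brown, Lee, Obata and Ruan \cite{BLOR}, we use it in a form which only requires a power bound on the concentration of the directions. To pass from an averaged estimate to a uniform one we use the $L^1$ norm of Littlewood--Paley pieces, as Jin and Sahlsten \cite{JS} and Algom, Rodriguez Hertz and Wang \cite{ARW} do for projections of fractal measures.

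These methods control the density off a small set of values. The main difficulty is to show that the exceptional set is empty. Theorem \ref{thm:C} below is designed for this. It says that the renormalizations of one level set cannot concentrate on a set which is small along every line. There are two steps in its proof.
\begin{itemize}
\item A renormalized piece remembers its most recent digits. Level sets branch exponentially, while there are few states at a given resolution. So many pieces must merge, and just before merging they are close but distinct.
\item Renormalizing these nearby pieces together superposes their exceptional values. Either the local number of exceptional values grows by a power, or these values nearly fill a segment.
\end{itemize}
The growth can occur only boundedly many times. This kind of iteration is familiar from dimension increment arguments such as \cite{BFLM}. An induction on the rank of a projection of $W$ then leads from segments to the whole space.

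\subsection{Organization of this paper}

Section \ref{sec:prelim} describes the renormalization. In Section \ref{sec:setting} we introduce slices and state the main technical result, Theorem \ref{thm:C}. Section \ref{sec:nondeg} contains quantitative forms of non-degeneracy, and Section \ref{sec:proofC} proves Theorem \ref{thm:C}. We bound the size of slices in Section \ref{sec:slices} and the oscillation of the density in Section \ref{sec:osc}. The results stated above are deduced in Section \ref{sec:main}. The flattening lemma is proved in the appendix.

\section{Preliminaries on Weierstrass-type functions}\label{sec:prelim}

From now on $W$ is non-degenerate, and $\gamma=1/(b\lambda)<1$. We write $\|\cdot\|$ for the supremum norm on $[0,1]$. The letters $c,C$ denote positive constants which may change from line to line. They never depend on the scale, nor on the variables $\pi,\omega,y$ below.

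\subsection{Renormalization}

Let $\Omega$ be the compact ring of $b$-adic integers, with Haar probability $\PP$. For $\omega\in\Omega$, let $\omega_n\in\{0,\dots,b^n-1\}$ be its residue modulo $b^n$. Define
\[
\Phi_\omega(x)=\sum_{n\ge1}\lambda^{-n}\Big[\phi\Big(\frac{x+\omega_n}{b^n}\Big)-\phi\Big(\frac{\omega_n}{b^n}\Big)\Big],\qquad
W_\omega=W-W(0)+\Phi_\omega .
\]
On a fixed complex neighborhood of $[0,1]$, the $n$-th term is holomorphic and $O(\gamma^n)$. Thus $\Phi_\omega$ is holomorphic there and depends continuously on $\omega$. Fix $C_0\ge\sup_\omega\|W_\omega\|$ and an integer $A$ with $\gamma^A\le\lambda^2$. Then
\begin{equation}\label{eq:close}
\|W_\omega-W_{\omega'}\|\le C\lambda^{2i}\qquad\text{if }\omega\equiv\omega'\pmod{b^{Ai}}.
\end{equation}

For an integer $0\le v<b^l$, let $I_{l,v}=[vb^{-l},(v+1)b^{-l}]$. We call it an interval of \emph{level} $l$. When $l$ is understood we write $v*\omega=v+b^l\omega$. Shifting the index of summation gives
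\begin{equation}\label{eq:renorm}
W_\omega\Big(\frac{v+x}{b^l}\Big)=W_\omega\Big(\frac v{b^l}\Big)+\lambda^lW_{v*\omega}(x).
\end{equation}
In particular, if $D=\Phi_\omega-\Phi_{\omega'}$, then
\begin{equation}\label{eq:diff}
\Phi_{v*\omega}(x)-\Phi_{v*\omega'}(x)=\lambda^{-l}\Big[D\Big(\frac{v+x}{b^l}\Big)-D\Big(\frac v{b^l}\Big)\Big].
\end{equation}

\subsection{The dichotomy of Ren and Shen}

We have $\Phi'_\omega(x)=\sum_{n\ge1}\gamma^n\phi'((x+\omega_n)/b^n)$. Up to sign, this is the function denoted by $Y$ in \cite{RS}.

\begin{theorem}[{\cite[Theorem A]{RS}}]
Let $\phi$ be real-valued, analytic and $\ZZ$-periodic. If $W$ is not Lipschitz, then $\Phi'_\omega-\Phi'_{\omega'}\not\equiv0$ whenever $\omega\ne\omega'$.
\end{theorem}

Applying this to $\langle e,\phi\rangle$ and using analyticity, we obtain
\begin{equation}\label{eq:ND}
\langle e,\Phi'_\omega-\Phi'_{\omega'}\rangle\not\equiv0\ \text{ on }[0,1]\qquad(e\ne0,\ \omega\ne\omega').
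\end{equation}
For $\phi(x)=e^{2\pi ix}$ this can be seen directly. The left side is then an absolutely convergent trigonometric series with the distinct frequencies $\pm b^{-n}$, and one of its coefficients is nonzero.

\section{Slices, basic estimates and statement of Theorem \ref{thm:C}}\label{sec:setting}

Until the proof of Theorem \ref{thm:B}, we assume that $b\lambda^m>1$.

\subsection{Setting and the statement of the main technical theorem}

For $0\le r\le m$, let $\Pi_r$ be the set of linear maps $\RR^m\to\RR^r$ with orthonormal rows. Given $\pi\in\Pi_r$, a \emph{state} is a pair $(\omega,y)\in\Omega\times\RR^r$. Its \emph{children} of level $l$ are the states
\[
(v*\omega,y_v),\qquad y_v=\lambda^{-l}\big(y-\pi W_\omega(vb^{-l})\big),\qquad 0\le v<b^l.
\]
By \eqref{eq:renorm}, the children of level $q$ of the children of level $p$ are the children of level $p+q$. The \emph{slice} of rank $r$ and level $l$ through $(\omega,y)$ is
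\[
Z_l(\pi,\omega,y)=\{0\le v<b^l:\dist(y,\pi W_\omega(I_{l,v}))\le\lambda^l\}.
\]
Again by \eqref{eq:renorm},
\begin{equation}\label{eq:tree}
Z_{p+q}(\pi,\omega,y)=\{vb^q+u:\ v\in Z_p(\pi,\omega,y),\ u\in Z_q(\pi,v*\omega,y_v)\}.
\end{equation}
We will often use that, for a fixed $C$, the set $\{v:|y_v|\le C\}$ is covered by boundedly many slices.

Let $N_r(l)$ be the largest cardinality of a slice of rank $r$ and level $l$. This sequence is submultiplicative by \eqref{eq:tree}. So there is $s_r$ such that
\begin{equation}\label{eq:fekete}
e^{s_rl}\le N_r(l)\le e^{s_rl+o(l)}.
\end{equation}
Put $\sigma_r=\log(b\lambda^r)$. All the $b^l$ indices are covered by $C\lambda^{-rl}$ slices, so
\[
0<\sigma_r\le s_r\le\log b,\qquad s_0=\sigma_0 .
\]

\begin{dfn}[Thin targets]
Let $1\le r\le m$. A \emph{target of depth $i$} is a family $(B_\omega)_{\omega\in\Omega}$ of subsets of $\{y\in\RR^r:|y|\le C_0+1\}$ such that $B_\omega$ depends only on $\omega$ modulo $b^{Ai}$. It is \emph{$\eta$-thin} if every $\lambda^i$-separated subset of any $B_\omega$ which lies within distance $\lambda^i$ of a line has at most $\lambda^{-(1-\eta)i}$ elements.
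\end{dfn}

\begin{ltheorem}\label{thm:C}
Let $1\le r\le m$ and $\eta\in(0,1)$. There are an integer $M$ and $\kappa>0$ with the following property. If $i$ is large, $n=Mi$, and $(B_\omega)$ is an $\eta$-thin target of depth $i$, then for every $\pi\in\Pi_r$ and every state $(\omega,y)$,
\[
\#\{0\le v<b^n:\ y_v\in B_{v*\omega}\}\le e^{s_rn-\kappa i}.
\]
\end{ltheorem}

\subsection{Flattening of slices}

For a finite set $U\subset\ZZ$, write $\widehat U(t)=\sum_{u\in U}e^{2\pi iut}$. The following lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lem:flat}
For every $\eta>0$ there is an integer $N\ge2$ such that, for all large $l$, every slice $Z$ of rank $r$ and level $l$ satisfies
\[
\int_0^1|\widehat Z(t)|^{2N}dt\le e^{2Ns_rl}\,b^{-(1-\eta)l}.
\]
\end{lem}

The integral counts solutions of a linear equation in $Z$, so it is monotone in $Z$. Hence the same bound holds, up to a constant factor, for a set covered by boundedly many slices.

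\section{Some consequences of non-degeneracy}\label{sec:nondeg}

The first lemma says that the differences $\Phi_\omega-\Phi_{\omega'}$ behave like polynomials of bounded degree.

\begin{lem}\label{lem:poly}
There are an integer $K\ge1$ and $C_1\geq 1$ such that the following holds. Let $r\ge1$, $\pi\in\Pi_r$, $\omega\ne\omega'$, and $\Delta=\pi(\Phi_\omega-\Phi_{\omega'})$. Then:
\begin{enumerate}
\item $\|\Delta'\|+\|\Delta''\|\le C_1\|\Delta\|$.
\item $\diam\Delta(I)\ge C_1^{-1}|I|^K\|\Delta\|$ for every interval $I\subset[0,1]$.
\item For $0<\tau<1$, the set $\{x\in[0,1]:|\Delta'(x)|\le\tau\|\Delta\|\}$ is covered by $K$ intervals of length $C_1\tau^{1/K}$.
\item If $\omega\not\equiv\omega'\pmod{b^l}$, then $\|\Delta\|\ge C_1^{-1}b^{-Kl}$.
\end{enumerate}
\end{lem}

\begin{proof}
It is enough to treat $r=1$. Indeed, (1) can be applied to each coordinate, and the other statements to a linear functional of $\Delta$ with the same norm as $\Delta$.

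Consider the functions $g=\langle e,\Phi'_\zeta-\Phi'_{\zeta'}\rangle$ with $|e|=1$ and $\zeta\not\equiv\zeta'\pmod b$. They form a compact family of holomorphic functions, which does not contain $0$ by \eqref{eq:ND}. Given $g_0$ in the family, choose a rectangle around $[0,1]$ on whose boundary $g_0$ does not vanish. For $g$ near $g_0$, factor out the zeros inside this rectangle. Rouch\'e's theorem, the maximum principle and compactness give
\[
g=Pu,\qquad \deg P<K,\qquad C^{-1}\le|u|\le C\ \text{ and }\ |u'|\le C\ \text{ on }[0,1],
\]
where $P$ is a complex polynomial and $K,C$ are uniform.

Let $n$ be maximal with $\omega\equiv\omega'\pmod{b^n}$. By \eqref{eq:diff}, $\Delta'(x)=\gamma^ng((\omega_n+x)/b^n)$ for some $g$ in the family. So $\Delta'$ has a factorization $Pu$ with the same properties. In particular $\|\Delta''\|\le C\|\Delta'\|$.

If $x\in[0,1]$, $a\in\CC$ and $|x-a|\ge\rho$, where $\rho\le1$, then $|x-a|\ge(\rho/2)\max_{x'\in[0,1]}|x'-a|$. Apply this to the roots of $P$. We get
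\[
|\Delta'(x)|\ge c\rho^{K-1}\|\Delta'\|
\]
outside at most $K-1$ intervals of length $2\rho$. Since $\Delta(0)=0$, we have $\|\Delta\|\le\|\Delta'\|$, and (3) follows.

Take $\rho=|I|/(4K)$. Then $I$ contains an interval of length $|I|/(2K)$ on which the last bound holds, and $\Delta'$ has constant sign there. Hence $\diam\Delta(I)\ge c|I|^K\|\Delta'\|$. This proves (2), and the case $I=[0,1]$ completes (1). Finally, (4) follows from \eqref{eq:diff} and (2) applied to the pair $\zeta,\zeta'$ on $I_{n,\omega_n}$, because $n<l$ and $\|\langle e,\Phi_\zeta-\Phi_{\zeta'}\rangle\|\ge c$.
\end{proof}

The second lemma quantifies how the slope $\Phi'_\omega(x)$ varies with $\omega$.

\begin{lem}\label{lem:slopes}
There is $\alpha>0$ such that, for every $x\in[0,1]$, unit vector $e$ and interval $J\subset\RR$,
\[
\PP\{\omega:\langle e,\Phi'_\omega(x)\rangle\in J\}\le C|J|^\alpha .
\]
\end{lem}

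\begin{proof}
For $0\le v<b^n$,
\begin{equation}\label{eq:slope}
\Phi'_{v*\omega}(x)=\gamma^n\Phi'_\omega\big((v+x)/b^n\big)+(\text{a term independent of }\omega).
\end{equation}
Let $d(x,e)$ be the diameter of $\{\langle e,\Phi'_\omega(x)\rangle:\omega\in\Omega\}$. This is a continuous function. If $d(x,e)=0$, then $d(\cdot,e)$ vanishes at all the points $(v+x)/b^n$, hence everywhere. This contradicts \eqref{eq:ND}. So $d\ge d_0>0$.

Fix $n$ so large that the values of $\langle e,\Phi'_\omega(x)\rangle$ on any residue class modulo $b^n$ have diameter at most $d_0/4$. An interval of length at most $d_0/4$ then misses all the values on at least one class. Let $Q(\rho)$ be the supremum of our probability over $x$, $e$ and $|J|\le\rho$. By \eqref{eq:slope}, $Q(\rho)\le(1-b^{-n})Q(\gamma^{-n}\rho)$ for $\rho\le d_0/4$. The lemma follows by iteration.
\end{proof}

\section{Proof of Theorem \ref{thm:C}}\label{sec:proofC}

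\subsection{Notations}

Fix $r$ and $\eta$, and write $s=s_r$. Choose an integer $A_1$ with $b^{A_1}\ge\lambda^{-5}$. For a given $i$, set
\[
l=A_1i,\qquad T=b^l,\qquad R=T^{K+2},\qquad L=2(K+2)l .
\]
Thus $b^L=R^2$, and $R=\lambda^{-A_2i}$ for a constant $A_2$. There is a constant $A_3$ such that, for $i$ large and $j\ge A_3i$,
\begin{equation}\label{eq:room}
j-L\ge(A+1)i,\qquad R\lambda^j\le\lambda^L,\qquad T\lambda^{j-l}<C_1^{-1}b^{-Kl}.
\end{equation}
Let $\eta'=\eta/(4A_2)$, and let $N$ be given by Lemma \ref{lem:flat} for $\eta'$. Choose $\epsilon>0$, independent of $i$, such that
\begin{equation}\label{eq:eps}
R^{2N\epsilon+\eta'}\le\lambda^{-\eta i/2},\qquad R^\epsilon\le e^{sl/(8K)}.
\end{equation}
Finally, put
\[
C_2=A\log b+r\log(1/\lambda)+1,\qquad c_0=\frac{s}{2s+4C_2},\qquad n_0=\lceil2r/\epsilon\rceil+1,
\]
and choose an integer $M$ with $c_0^{n_0}M\ge A_3$.

Suppose that, for this $M$, no $\kappa>0$ works. Then along a sequence $i\to\infty$ there are $\eta$-thin targets, maps $\pi$ and states for which the number in Theorem \ref{thm:C} is at least $e^{sMi-o(i)}$. We work along this sequence. Choose $\Lambda=\Lambda(i)\to\infty$ with $\log\Lambda=o(i)$ such that this number is at least $\Lambda^{-1}e^{sMi}$, and such that $N_r(q)\le\Lambda e^{sq}$ for all $q\le(M+1)i$. We write $X\lessapprox Y$ if $X\le\Lambda^CY$ with $C$ independent of $i$.

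\subsection{Heavy states and packets}

For $i\le j\le(M+1)i$ and $0\leq\rho<1$, define
\[
H_j^\rho(\omega,y)=\#\{0\le v<b^{j-i}:\dist(y_v,B_{v*\omega})\le\rho\lambda^i\}.
\]
This vanishes unless $|y|\le2C_0+2$. Moreover,
\begin{equation}\label{eq:H}
H^\rho_j\lessapprox e^{s(j-i)},\qquad H^\rho_j(\omega,y)=\sum_{0\le v<b^p}H^\rho_{j-p}(v*\omega,y_v)\quad(p\le j-i).
\end{equation}

We call a state \emph{heavy at depth $j$} if $H_j^\rho(\omega,y)\ge\Lambda^{-C}e^{s(j-i)}$ with $\rho=C/R$. The constant $C$ increases at each step of the argument. Each step lowers the depth by at least $i$, so there are at most $M$ steps, and $C$ stays bounded independently of $i$. By assumption, there is a heavy state at depth $(M+1)i$. We need two observations.
\begin{itemize}
\item[(H1)] If $(\omega,y)$ is heavy at depth $i$, then $\dist(y,B_\omega)<\lambda^i$.
\item[(H2)] Suppose that $j\ge(A+1)i$ and $\|\pi(\Phi_\omega-\Phi_{\omega'})\|\le C\lambda^j/R$. If $(\omega,y)$ is heavy at depth $j$, then so is $(\omega',y)$.
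\end{itemize}
For (H2), note that $B_{v*\omega}=B_{v*\omega'}$ because $j-i\ge Ai$, and that $y_v$ changes by at most $C\lambda^i/R$.

\begin{lem}\label{lem:descent}
Let $p\le j-i$.
\begin{enumerate}
\item A heavy state at depth $j$ has $\gtrapprox e^{sp}$ children of level $p$ which are heavy at depth $j-p$.
\item Let $Y$ be a finite nonempty set of diameter at most $C\lambda^p$ such that $(\omega,y)$ is heavy at depth $j$ for each $y\in Y$. Then there are $\gtrapprox e^{sp}$ indices $v$ for each of which $\gtrapprox\#Y$ of the states $(v*\omega,y_v)$, $y\in Y$, are heavy at depth $j-p$.
\end{enumerate}
\end{lem}

\begin{proof}
The sum in \eqref{eq:H} has $\lessapprox e^{sp}$ nonzero terms, each of size $\lessapprox e^{s(j-p-i)}$. Its value is $\gtrapprox e^{s(j-i)}$. This gives (1). In (2), the indices of the nonzero terms for all $y\in Y$ lie in boundedly many slices. So there are $\lessapprox e^{sp}$ of them in total. By (1), there are $\gtrapprox e^{sp}\#Y$ pairs $(y,v)$ with a heavy child, and (2) follows.
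\end{proof}

\begin{dfn}[Packets and clusters]
A \emph{packet} at depth $j$ is a triple $(\omega,z,Y)$, where $Y$ is a nonempty $\lambda^j$-separated subset of the ball $B(z,R\lambda^j)\subset\RR^r$, and $(\omega,y)$ is heavy at depth $j$ for all $y\in Y$. Its \emph{size} is $\#Y$. Two packets at depth $j$ are \emph{close} if
\[
|z-z'|\le R\lambda^j\quad\text{and}\quad\|\pi(\Phi_\omega-\Phi_{\omega'})\|\le T\lambda^j .
\]
A \emph{cluster} is a family of at least $e^{sl/4}$ packets at depth $j$, any two of which satisfy
\[
|z-z'|\le R\lambda^j\quad\text{and}\quad T\lambda^j<\|\pi(\Phi_\omega-\Phi_{\omega'})\|\le R\lambda^j .
\]
\end{dfn}

Every packet has size at most $CR^r$. We will reach a contradiction by constructing larger ones.

\subsection{Existence of clusters}

\begin{lem}\label{lem:cluster}
Suppose that there is a packet of size $S$ at depth $j$, where $c_0j\ge A_3i$. Then, at some depth in $[2c_0j,j]$, there is a cluster of packets of size $\gtrapprox S$.
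\end{lem}

\begin{proof}
We build families $\mathcal A_t$ of pairwise non-close packets at depth $j_t=j-tl$, of size $\gtrapprox S$, with $\#\mathcal A_t\ge e^{stl/2}$. The family $\mathcal A_0$ consists of the given packet.

By \eqref{eq:close}, two packets at depth $j_t$ are close if $\omega\equiv\omega'\pmod{b^{Aj_t}}$ and $|z-z'|\le\lambda^{j_t}$. Their centers lie in a bounded set. Hence $\#\mathcal A_t\le e^{C_2j_t}$. So, whenever $\mathcal A_t$ has been constructed, $s(j-j_t)/2\le C_2j_t$, that is, $j_t\ge2c_0j$. In particular \eqref{eq:room} holds at depth $j_t$, and the construction cannot go on forever. It remains to show that either $\mathcal A_t$ contains a cluster, or $\mathcal A_{t+1}$ can be constructed.

By Lemma \ref{lem:descent}(2), each $(\omega,z,Y)\in\mathcal A_t$ gives packets $(v*\omega,z_v,Y_v)$ at depth $j_t-l$, of size $\gtrapprox S$, for $\gtrapprox e^{sl}$ different indices $v<b^l$. Call them its offspring.

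Suppose that two offspring, with indices $v,v'$ and parents $(\omega,z,Y)$, $(\omega',z',Y')$, are close. By Lemma \ref{lem:poly}(4) and \eqref{eq:room}, $v=v'$. Let $\Delta=\pi(\Phi_\omega-\Phi_{\omega'})$. By \eqref{eq:diff}, $\diam\Delta(I_{l,v})\le2T\lambda^{j_t}$. Lemma \ref{lem:poly}(2) then gives
\[
\|\Delta\|\le2C_1T^{K+1}\lambda^{j_t}\le\tfrac12R\lambda^{j_t},\qquad\text{and so}\qquad|z-z'|\le2R\lambda^{j_t}.
\]

Assume first that some offspring is close to at least $e^{sl/3}$ offspring. These all have the same index, so their parents are distinct. The parents satisfy $\|\pi(\Phi_\omega-\Phi_{\omega'})\|\le R\lambda^{j_t}$ pairwise, and their centers lie in a ball of radius $2R\lambda^{j_t}$. A fixed proportion of them have centers within $R\lambda^{j_t}$ of each other. As they are pairwise non-close, they form a cluster.

Otherwise, a greedy selection yields $\gtrapprox e^{2sl/3}\#\mathcal A_t$ pairwise non-close offspring. For large $i$ this is at least $e^{sl/2}\#\mathcal A_t$, and we take them as $\mathcal A_{t+1}$.
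\end{proof}

\subsection{Transversality and growth}

The next lemma is the only place where thinness is used.

\begin{lem}\label{lem:growth}
Suppose that there is a cluster of packets of size at least $S$ at a depth $j\ge A_3i$, where $S\geq1$ is an integer. Then there is a packet of size at least $cR^\epsilon S$ at depth $j-L$.
\end{lem}

\begin{proof}
Write $\delta=\lambda^j$ and $x_v=vb^{-L}$. Let $(\omega^a,z^a,Y^a)$, $1\le a\le P$, be the packets of the cluster. We may assume that $\#Y^a=S$. For $v<b^L$, let
\[
E^a_v=\{y-\pi W_{\omega^a}(x_v):\ y\in Y^a,\ \text{the $v$-th child of }(\omega^a,y)\text{ is heavy}\}.
\]
For each $v$, all these sets lie within $3R\delta$ of $z^1-\pi W_{\omega^1}(x_v)$. By \eqref{eq:room}, the set $Z$ of indices $v$ for which one of them is nonempty is covered by boundedly many slices. By Lemma \ref{lem:descent}(1),
\begin{equation}\label{eq:mass}
\sum_{v\in Z}\#E^a_v\gtrapprox Se^{sL}\quad\text{for each }a,\qquad\#Z\lessapprox e^{sL}.
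\end{equation}

By \eqref{eq:diff} and Lemma \ref{lem:poly}(1),
\[
\|\pi(\Phi_{v*\omega^a}-\Phi_{v*\omega^1})\|\le C_1\lambda^{-L}b^{-L}R\delta=C_1\lambda^{j-L}/R .
\]
So (H2) shows that $(v*\omega^1,y)$ is heavy at depth $j-L$ for every $y\in\lambda^{-L}\bigcup_aE^a_v$. If for some $v$ the set $\bigcup_aE^a_v$ meets more than $R^\epsilon S$ cubes of the grid of side $\delta$, we can extract the required packet from it. We assume that this never happens and derive a contradiction.

\emph{Step 1: two packets overlap often.}
Apply the Cauchy--Schwarz inequality over the pairs consisting of an index $v\in Z$ and a cube meeting $\bigcup_a E^a_v$. By \eqref{eq:mass}, the number of tuples $(v,a,a',w,w')$ with $w\in E_v^a$ and $w'\in E_v^{a'}$ in the same cube is $\gtrapprox P^2R^{-\epsilon}Se^{sL}$. The number with $a=a'$ is $\lessapprox PSe^{sL}$. This is negligible, since $P\ge e^{sl/4}$ and $R^\epsilon\le e^{sl/8}$.

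Hence there are $a\ne a'$ such that, with $\Delta=\pi(\Phi_{\omega^a}-\Phi_{\omega^{a'}})$,
\begin{equation}\label{eq:triples}
\#\{(v,y,y')\in Z\times Y^a\times Y^{a'}:|y-y'-\Delta(x_v)|\le\sqrt r\,\delta\}\gtrapprox R^{-\epsilon}Se^{sL}.
\end{equation}
Each $v$ occurs in at most $CS$ triples. Recall that $T\delta<\|\Delta\|\le R\delta$.

\emph{Step 2: linearization.}
By Lemma \ref{lem:poly}(3) and \eqref{eq:tree}, the number of $v\in Z$ with $|\Delta'(x_v)|\le T^{-1/4}\|\Delta\|$ is $\lessapprox e^{sL-sl/(4K)}$. By \eqref{eq:eps}, we may remove them from $Z$ and keep \eqref{eq:triples}.

Choose $p$ with $b^p\asymp(\|\Delta\|/\delta)^{1/2}$. The intervals $I_{L,v}$, $v\in Z$, lie in $\lessapprox e^{sp}$ intervals of level $p$. So one of these, say $I$, carries $\gtrapprox R^{-\epsilon}Se^{s(L-p)}$ triples. Let $\theta=\Delta'(x_v)$ for one $v\in Z$ with $I_{L,v}\subset I$. By Lemma \ref{lem:poly}(1),
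\[
\Delta(x)=\text{const}+\theta x+O(\delta)\quad(x\in I),\qquad cT^{1/4}\le|\theta|b^{-p}/\delta\le CR^{1/2}.
\]
Choose $q$ with $b^q\asymp|\theta|b^{-p}/\delta$, and put $\theta_1=b^{-p-q}\theta$. Then $|\theta_1|\asymp\delta$, $p+q\le L$, and $\lambda^{-i}\le b^q\le R$.

Number the intervals of level $p+q$ in $I$ from left to right by $0\le u<b^q$. Let $U$ be the set of those which contain some $I_{L,v}$ with $v\in Z$. By \eqref{eq:tree}, each contains $\lessapprox e^{s(L-p-q)}$ such intervals, and $U$ is covered by boundedly many slices of level $q$. So, for a fixed vector $w_0$,
\[
\#\{(u,y,y')\in U\times Y^a\times Y^{a'}:|y-w_0-y'-u\theta_1|\le C\delta\}\gtrapprox R^{-\epsilon}Se^{sq}.
\]

Identify $\ZZ^r$ with a cubic lattice in $\RR^r$ whose first basis vector $e_1$ is $\theta_1$. Round $Y^a-w_0$ and $Y^{a'}$ to this lattice. Rounding is boundedly many to one, and the error above takes boundedly many values after rounding. Choose the most frequent value and absorb it into $w_0$. We obtain $X,X'\subset\ZZ^r$, each of size at most $S$, such that
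\[
\#\{(u,x')\in U\times X':x'+ue_1\in X\}\gtrapprox R^{-\epsilon}Se^{sq}.
\]

\emph{Step 3: a segment of heavy points.}
Partition $\ZZ^r$ into segments $J$ of $b^q$ consecutive points in the direction $e_1$. Put $X'_J=X'\cap J$ and $X_J=X\cap(J\cup(J+b^qe_1))$. Since $\sum_J(\#X_J+\#X'_J)\le3S$, some $J$ satisfies
\[
\mathcal N:=\#\{(u,x')\in U\times X'_J:x'+ue_1\in X_J\}\gtrapprox R^{-\epsilon}e^{sq}(\#X_J+\#X'_J)>0 .
\]
Regard $X_J$ and $X'_J$ as subsets of $\ZZ$. By the H\"older and Hausdorff--Young inequalities and Lemma \ref{lem:flat},
\begin{align*}
\mathcal N&\le\|\widehat U\|_{2N}\,\|\widehat{X_J}\|_2\,\|\widehat{X'_J}\|_{2N/(N-1)}\\
&\le Ce^{sq}\,(\#X_J\cdot\#X'_J)^{1/2}\big(b^{-(1-\eta')q}\,\#X'_J\big)^{1/(2N)}.
\end{align*}
Comparing the two bounds and using \eqref{eq:eps}, we find
\[
\#X'_J\gtrapprox R^{-2N\epsilon}b^{(1-\eta')q}\ge\lambda^{\eta i/2}b^q .
\]
Since $b^q\ge\lambda^{-i}$, some subsegment of $J$ with at most $\lambda^{-i}$ points contains $\gtrapprox\lambda^{-(1-\eta/2)i}$ points of $X'$. Thus $Y^{a'}$ has a subset of this cardinality which has diameter at most $C\lambda^{j-i}$ and lies within $C\lambda^j$ of a line.

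Apply Lemma \ref{lem:descent}(2) to this subset, with children of level $j-i$, and then use (H1). For some $\omega$, we get $\gtrapprox\lambda^{-(1-\eta/2)i}$ points which are $\lambda^i$-separated, within $\lambda^i$ of $B_\omega$, and within $C\lambda^i$ of a line. Thinness allows at most $C\lambda^{-(1-\eta)i}$ such points. This is a contradiction for large $i$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:C}]
We start with a packet of size one at depth $(M+1)i$. Suppose that we have a packet of size $S$ at a depth $j$ with $c_0j\ge A_3i$. Lemmas \ref{lem:cluster} and \ref{lem:growth} give a packet of size at least $R^{\epsilon/2}S$, at a depth at least $2c_0j-L\ge c_0j$. By the choice of $M$, this can be done $n_0$ times. The last packet has size at least $R^{r+\epsilon/2}$, which is impossible for large $i$.
\end{proof}

\section{The size of slices}\label{sec:slices}

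\begin{prop}\label{prop:slices}
For every $0\le r\le m$, we have $s_r=\sigma_r$.
\end{prop}

\begin{proof}
We argue by induction, starting from $r=0$. Suppose that $s_{r-1}=\sigma_{r-1}$, but that $\tau=(s_r-\sigma_r)/2$ is positive. Fix $\pi\in\Pi_r$ and a large $i$. Define a target by
\[
B_\omega=\{y:\#Z_i(\pi,\omega',y)\ge e^{(s_r-\tau)i}\text{ for some }\omega'\equiv\omega\ (\mathrm{mod}\ b^{Ai})\}.
\]

Take $P$ points of $B_\omega$ which are $\lambda^i$-separated and within $\lambda^i$ of a line. By \eqref{eq:close}, each of them is within $2\lambda^i$ of $\pi W_\omega(I_{i,v})$ for at least $e^{(s_r-\tau)i}$ indices $v$. Each index occurs for boundedly many of the points. Projecting along the line, we see that all these indices lie in boundedly many slices of rank $r-1$. Therefore
\[
P\le CN_{r-1}(i)e^{-(s_r-\tau)i}\le\lambda^{-i}e^{-\tau i+o(i)}.
\]
So the target is $\eta$-thin, for some $\eta>0$ independent of $i$ and $\pi$.

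Let $n=Mi$ be as in Theorem \ref{thm:C}. In \eqref{eq:tree}, separate the indices $v\in Z_n$ according to whether $y_v\in B_{v*\omega}$. This gives
\[
N_r(n+i)\le e^{s_rn-\kappa i}N_r(i)+N_r(n)e^{(s_r-\tau)i}.
\]
For large $i$, the right side is less than $e^{s_r(n+i)}$. This contradicts \eqref{eq:fekete}.
\end{proof}

For a function $\chi$ on $\RR^m$, write $\chi_\delta=\delta^{-m}\chi(\cdot/\delta)$.

\begin{cor}\label{cor:bounded}
Let $\chi$ be Lipschitz with compact support, and let $\delta=\lambda^j$. Uniformly in $\omega$ and $y$,
\[
\Big|\int_0^1\chi_\delta(y-W_\omega(x))\,dx\Big|\le e^{o(j)}.
\]
If $W_\omega$ is replaced by a measurable function $f$ with $\|f-W_\omega\|\le C\delta$, the integral changes by at most $e^{o(j)}\|f-W_\omega\|/\delta$.
\end{cor}

\begin{proof}
Both integrands vanish outside a set of measure $Cb^{-j}N_m(j)\le e^{o(j)}\delta^m$. They are bounded by $C\delta^{-m}$, and their difference is bounded by $C\delta^{-m-1}\|f-W_\omega\|$.
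\end{proof}

\section{Oscillation estimates}\label{sec:osc}

Fix a smooth probability density $\varphi$ on $\RR^m$ supported in $B(0,1/2)$. Let
\[
\chi=\varphi*\varphi,\qquad\psi=\chi_\lambda-\chi=\psi^-*\psi^+,\qquad\text{where }\psi^\pm=\varphi_\lambda\pm\varphi .
\]
We study the Littlewood--Paley pieces
\[
F_j(\omega,y)=\int_0^1\psi_{\lambda^j}(y-W_\omega(x))\,dx ,
\]
which vanish for $|y|>C_0+1$. Write $\sigma=\sigma_m$. By \eqref{eq:renorm},
\begin{equation}\label{eq:F}
F_{j+n}(\omega,y)=e^{-\sigma n}\sum_{0\le v<b^n}F_j(v*\omega,y_v).
\end{equation}
The goal of this section is to show that $F_j$ tends to zero exponentially and uniformly.

\subsection{An estimate on average}

\begin{prop}\label{prop:L2}
We have $\int_\Omega\|F_j(\omega,\cdot)\|_2^2\,d\PP(\omega)\le Ce^{-cj}$.
\end{prop}

\begin{proof}
Let $\delta=\lambda^j$ and $l=\lfloor c_1j\rfloor$, with $j$ large. Choose $n$ so that $R:=\gamma^n/\delta\asymp b^{l/2}$. If the constant $c_1>0$ is small enough, then $n\ge l$ and $R\delta\le\lambda^l$.

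Fix $0\le w<b^n$, and regard it also as an element of $\Omega$. We average over $\omega=w+b^n\zeta$, and denote integration in $\zeta$ by $\EE$. Let $\theta=(\Phi'_\zeta-\Phi'_0)(w/b^n)$. By \eqref{eq:diff},
\[
W_\omega(x)=W_w(x)+R\delta\,\theta\,vb^{-l}+O(\delta/R)\qquad(x\in I_{l,v}).
\]
Set
\[
g_v(y)=\int_{I_{l,v}}\psi^+_\delta(y-W_w(x))\,dx,\qquad
\widetilde F(y)=\sum_{v}(\psi^-_\delta*g_v)(y-R\delta\theta vb^{-l}).
\]
By Corollary \ref{cor:bounded}, $|F_j(\omega,\cdot)-\widetilde F|\le e^{o(j)}/R$. So it suffices to estimate $\EE\|\widetilde F\|_2^2$.

By \eqref{eq:renorm} and Corollary \ref{cor:bounded}, $|g_v|\le e^{-\sigma l+o(j)}$. Both $g_v$ and the $v$-th term of $\widetilde F$ are supported within $C\lambda^l$ of $W_w(vb^{-l})$. In particular,
\begin{equation}\label{eq:gv}
\sum_v\|g_v\|_2^2\le e^{-\sigma l+o(j)}.
\end{equation}
Divide the indices $v$ into classes $Z$, according to the cube of the $\lambda^l$-grid which contains $W_w(vb^{-l})$. Each class is covered by boundedly many slices of rank $m$. The corresponding parts of $\widetilde F$ have supports with bounded overlap. By Plancherel's theorem,
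\begin{equation}\label{eq:planch}
\|\widetilde F\|_2^2\le C\sum_Z\int|\widehat{\psi^-}(\delta\xi)|^2\Big|\sum_{v\in Z}\widehat{g_v}(\xi)e^{2\pi itv/b^l}\Big|^2d\xi,
\qquad t=-R\delta\langle\xi,\theta\rangle .
\end{equation}

\begin{claim}
There is $\epsilon>0$ such that, if $R^{-1/2}\le\delta|\xi|\le R^{1/2}$ and $\sum_{v\in Z}|a_v|^2=1$, then
\[
\EE\Big|\sum_{v\in Z}a_ve^{2\pi itv/b^l}\Big|^2\le CR^{-2\epsilon}e^{\sigma l}.
\]
\end{claim}

\begin{proof}
We have $|t|\le CR^{3/2}<b^l/2$. By Lemma \ref{lem:slopes}, $t$ lies in any given unit interval with probability at most $CR^{-\alpha/2}$. Let $N$ be given by Lemma \ref{lem:flat} for $\eta=\alpha/8$, and let $\epsilon=\alpha/(16N)$.

The coefficients with $|a_v|>R^\epsilon e^{-\sigma l/2}$ have total absolute value at most $R^{-\epsilon}e^{\sigma l/2}$, which is acceptable. Let $P(t)$ be the sum of the other terms, and let $Q=P^N$. Expanding the power, and using Lemma \ref{lem:flat} with $s_m=\sigma$, we get
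\[
\int_{-b^l/2}^{b^l/2}|Q(t)|^2dt\le b^lR^{2N\epsilon}e^{-N\sigma l}\int_0^1|\widehat Z|^{2N}\le CR^{2N\epsilon+\alpha/4}e^{N\sigma l}.
\]
On a unit interval, $\sup|Q|^2\le\int(|Q|^2+2|QQ'|)$. Over a full period, $\|Q'\|_2\le2\pi N\|Q\|_2$. Summing over unit intervals gives
\[
\EE|P|^{2N}\le CR^{2N\epsilon-\alpha/4}e^{N\sigma l}=CR^{-2N\epsilon}e^{N\sigma l}.
\]
The claim follows from H\"older's inequality.
\end{proof}

For the remaining $\xi$, we have $|\widehat{\psi^-}(\delta\xi)|\le CR^{-1/2}$, because $\psi^-$ is smooth and has integral zero. For these we use the Cauchy--Schwarz inequality and $\#Z\le e^{\sigma l+o(j)}$. Now \eqref{eq:gv} and \eqref{eq:planch} give $\EE\|\widetilde F\|_2^2\le e^{o(j)}(R^{-2\epsilon}+R^{-1})$. This bound is uniform in $w$.
\end{proof}

\subsection{A pointwise estimate}

For $\pi\in\Pi_r$ and $y\in\RR^r$, define
\[
G^\pi_j(\omega,y)=\int_{\pi^{-1}(y)}|F_j(\omega,\cdot)|,\qquad E_r(j)=\sup_{\pi,\omega,y}G_j^\pi(\omega,y),
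\]
where we integrate with respect to $(m-r)$-dimensional measure. Thus $E_0$ is the largest $L^1$ norm of $F_j$, and $E_m$ is its supremum. Integrating \eqref{eq:F} over a fiber gives
\begin{equation}\label{eq:G}
G^\pi_{j+n}(\omega,y)\le e^{-\sigma_rn}\sum_{0\le v<b^n}G^\pi_j(v*\omega,y_v).
\end{equation}
In particular, $E_r(j+1)\le CE_r(j)$.

\begin{prop}\label{prop:sup}
For every $0\le r\le m$, we have $E_r(j)\le Ce^{-cj}$.
\end{prop}

\begin{proof}
It suffices to prove the bound along an arithmetic progression. For $r=0$, use \eqref{eq:G} with $n=Aj$. By \eqref{eq:close} and Corollary \ref{cor:bounded},
\[
E_0((A+1)j)\le\int_\Omega\|F_j(\omega,\cdot)\|_1\,d\PP(\omega)+e^{o(j)}\lambda^j .
\]
This is exponentially small by Proposition \ref{prop:L2}.

Suppose now that $E_{r-1}(j)\le Ce^{-\beta j}$ with $\beta>0$. Fix $\tau>0$ with $(2r+1)\tau<\beta$ and $e^{-2\tau}>\lambda$. For $\pi\in\Pi_r$ and large $i$, define
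\[
B_\omega=\{y:G^\pi_i(\omega',y)\ge e^{-\tau i}\text{ for some }\omega'\equiv\omega\ (\mathrm{mod}\ b^{Ai})\}.
\]
By \eqref{eq:close} and Corollary \ref{cor:bounded}, $G_i^\pi(\omega,\cdot)\ge e^{-\tau i}/2$ on the ball of radius $\lambda^ie^{-2\tau i}$ about any point of $B_\omega$.

The integral of $G^\pi_i(\omega,\cdot)$ along any line is at most $E_{r-1}(i)$. Suppose that $P$ points of $B_\omega$ are $\lambda^i$-separated and within $\lambda^i$ of a line. Integrating over the $2\lambda^i$-neighborhood of the line, we get
\[
Pe^{-\tau i}(\lambda^ie^{-2\tau i})^r\le C\lambda^{(r-1)i}e^{-\beta i}.
\]
So the target is $\eta$-thin for a fixed $\eta>0$. Also, $E_r(i)\le e^{o(i)}$ by Corollary \ref{cor:bounded}. With $n=Mi$, Theorem \ref{thm:C}, Proposition \ref{prop:slices} and \eqref{eq:G} give
\[
E_r(n+i)\le e^{-\sigma_rn}\big(e^{\sigma_rn-\kappa i}E_r(i)+CN_r(n)e^{-\tau i}\big)\le e^{o(i)}(e^{-\kappa i}+e^{-\tau i}).\qedhere
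\]
\end{proof}

\section{Proof of the other main theorems}\label{sec:main}

Let $\mathcal F_a$ be the set of functions $f=W_\omega+h$ with $\omega\in\Omega$ and $\Lip(h)\le a$. Since $W-W_0$ is Lipschitz, each function in the introduction belongs to some $\mathcal F_a$. By \eqref{eq:renorm},
\begin{equation}\label{eq:f}
f\Big(\frac{v+x}{b^l}\Big)=f\Big(\frac v{b^l}\Big)+\lambda^l\big(W_{v*\omega}(x)+h_v(x)\big),\qquad\|h_v\|\le\Lip(h_v)\le a\gamma^l .
\end{equation}

\subsection{The supercritical case}

\begin{proof}[Proof of Theorem \ref{thm:A}]
All estimates in this proof are uniform over $f\in\mathcal F_a$. Let $N^f(l)$ be the maximum, over $y$, of the number of $v$ with $\dist(y,f(I_{l,v}))\le\lambda^l$. By \eqref{eq:f},
\[
N^f(l+q)\le CN^f(l)N_m(q)\qquad\text{whenever }a\gamma^l\le\lambda^q,
\]
with $C$ independent of $q$. Iterate this for a fixed $q$, and then let $q\to\infty$. Proposition \ref{prop:slices} gives $N^f(l)\le e^{\sigma l+o(l)}$.

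Let $\mu=f_*\Leb$. Write $j=l+i$ with $i=\lfloor j/(A+1)\rfloor$, so that $\gamma^l\le\lambda^{2i}$. Decompose $[0,1]$ into intervals of level $l$. By \eqref{eq:f}, Corollary \ref{cor:bounded} and Proposition \ref{prop:sup},
\[
\|\mu*\psi_{\lambda^j}\|_\infty\le Ce^{-\sigma l}N^f(l)\big(E_m(i)+e^{o(i)}\lambda^i\big)\le Ce^{-cj}.
\]
Hence the series
\[
\mu=\mu*\chi+\sum_{j\ge0}\mu*\psi_{\lambda^j}
\]
converges uniformly. Its $j$-th term has size at most $Ce^{-cj}$ and Lipschitz constant at most $C\lambda^{-(m+1)j}$. So the sum is H\"older continuous. This proves (1).

The set where the density is positive is open, nonempty and contained in $f([0,1])$. By \eqref{eq:f}, the restriction of $f$ to any $I_{l,v}$ is a rescaled member of $\mathcal F_a$. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:level}]
Let $d=1-mH$, so that $b^d=b\lambda^m$. Every interval of level $l$ which meets $f^{-1}(y)$ is mapped into $B(y,C\lambda^l)$. As the density is bounded, there are at most $Cb^{dl}$ such intervals. This gives finiteness.

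Suppose that the density is positive at $y$. Let $\nu$ be a weak limit of the measures $\chi_\delta(y-f(x))\,dx$ as $\delta\to0$. It is nonzero and supported on $f^{-1}(y)$. The densities are uniformly bounded on $\mathcal F_a$, so by \eqref{eq:f} each of these measures gives mass at most $Cb^{-dl}$ to every $I_{l,v}$. Thus $\nu(I)\le C|I|^d$ for all intervals $I$, and the mass distribution principle applies.
\end{proof}

\subsection{The critical case}

We first show that a critical curve of positive volume would produce a tiling, by a density point argument in the spirit of Schief \cite{Sch}. We then show that the tiling cannot survive a change of slope.

\begin{proof}[Proof of Theorem \ref{thm:B}]
If $b\lambda^m<1$, it suffices to cover the image by $b^l$ balls of radius $C\lambda^l$. So let $b\lambda^m=1$. Put $K_\omega=W_\omega([0,1])$. These sets vary continuously in the Hausdorff metric. Hence $\Leb(K_\omega)$ is upper semicontinuous, and it attains its maximum $V$.

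By \eqref{eq:f}, the volume of $f([0,1])$ is at most the largest volume of an $a\gamma^l$-neighborhood of some $K_\omega$. By compactness, this tends to $V$ as $l\to\infty$. We assume that $V>0$ and seek a contradiction.

By \eqref{eq:renorm}, $\Leb(K_\omega)\le b^{-l}\sum_v\Leb(K_{v*\omega})$. So if $\omega$ is a maximum point, then so are all the points $v*\omega$. These are dense, and therefore $\Leb(K_\omega)=V$ for every $\omega$. It follows that, for each $l$, the sets $W_\omega(I_{l,v})$ are disjoint up to null sets and have volume $b^{-l}V$. Their diameters tend to zero, so
\begin{equation}\label{eq:uniform}
(W_\omega)_*\Leb=V^{-1}\Leb|_{K_\omega}\qquad\text{for every }\omega .
\end{equation}

\begin{claim}
Every $K_\omega$ has nonempty interior.
\end{claim}

\begin{proof}
By \eqref{eq:uniform}, we can choose $x$ such that $W_0(x)$ is a density point of $K_0$ and every finite word occurs in the $b$-adic expansion of $x$. Along some sequence $l\to\infty$, the integers $v_l=\lfloor b^lx\rfloor$ converge to $\omega$ in $\Omega$.

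Magnify $K_0$ by $\lambda^{-l}$ about $W_0(v_lb^{-l})$. It becomes a union of translates of the sets $K_v$, $0\le v<b^l$, one of which is $K_{v_l}$ itself. These tiles have volume $V$ and bounded diameter, and they are disjoint up to null sets. So boundedly many of them meet the open ball $B=B(0,C_0+1)$. They cover all but $o(1)$ of its volume.

Pass to a subsequence along which these tiles converge. The limit tiles are compact and have volume $V$, so the indicator functions converge in $L^1$. Hence the limit tiles are disjoint up to null sets and cover $B$. One of them is $K_\omega$. The complement in $B$ of the others is a nonempty open subset of $K_\omega$.
\end{proof}

Fix $\omega$ whose digit sequence contains every finite word, and an open ball $B'\subset K_\omega$. Write $\omega=\omega_n+b^n\zeta^{(n)}$. Let $\zeta,\zeta'\in\Omega$ be arbitrary. Along some sequence $n\to\infty$, we have $\omega_n/b^n\to0$ and $\zeta^{(n)}\to\zeta$. Put $\omega^{(n)}=\omega_n+b^n\zeta'$. By \eqref{eq:diff}, uniformly in $x$,
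\[
\gamma^{-n}\big(W_{\omega^{(n)}}(x)-W_\omega(x)\big)\longrightarrow\theta x,\qquad\text{where }\theta=\Phi'_{\zeta'}(0)-\Phi'_\zeta(0).
\]
Let $g\ge0$ be smooth and compactly supported in $B'$. By \eqref{eq:uniform},
\[
\int_0^1 g(W_{\omega^{(n)}}(x))\,dx\le V^{-1}\int g=\int_0^1g(W_\omega(x))\,dx .
\]
Subtract, divide by $\gamma^n$ and pass to the limit. We obtain
\[
\int_0^1x\,\langle\nabla g(W_\omega(x)),\theta\rangle\,dx\le0 .
\]
Exchanging $\zeta$ and $\zeta'$ gives equality. By Lemma \ref{lem:slopes}, the vectors $\theta$ span $\RR^m$. Hence the measure $(W_\omega)_*(x\,dx)$ has zero distributional gradient in $B'$. So it equals $x_0V^{-1}\Leb$ on $B'$, for some constant $x_0$.

Evaluate this measure on a set $W_\omega(I_{l,v})$ contained in $B'$. By \eqref{eq:uniform} and the disjointness of the tiles, $\int_{I_{l,v}}x\,dx=x_0b^{-l}$. Thus every such interval has midpoint $x_0$. This is absurd, because $W_\omega^{-1}(B')$ contains two disjoint $b$-adic intervals.
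\end{proof}

\appendix
\section{An estimate involving the inverse theorem}\label{app}

We use the following part of \cite[Theorem 2.1]{Shm}, with exponent $q=2$. Norms are taken with respect to counting measure.

\begin{theorem}[Shmerkin]\label{thm:inverse}
For every $\epsilon>0$ and $D_0$, there are an integer $D\ge D_0$ and $\epsilon'>0$ such that the following holds for all large multiples $n$ of $D$. Let $\mu,\nu$ be probability measures on $\ZZ/2^n\ZZ$ with $\|\mu*\nu\|_2\ge2^{-\epsilon'n}\|\mu\|_2$. After translating $\mu$ and $\nu$, there are sets $X\subset\supp\mu$ and $Y\subset\supp\nu$ such that:
\begin{enumerate}
\item $\|\mu|_X\|_2\ge2^{-\epsilon n}\|\mu\|_2$, and $\mu(x)\le2\mu(x')$ for $x,x'\in X$.
\item $\nu(Y)\ge2^{-\epsilon n}$.
\item For each $0\le t<n/D$ there is a number $R'_t$ such that every dyadic interval of length $2^{n-tD}$ meeting $X$ has exactly $R'_t$ dyadic subintervals of length $2^{n-(t+1)D}$ meeting $X$. The same holds for $Y$, with numbers $R''_t$.
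\item For each $t$, either $R''_t=1$ or $R'_t\ge2^{(1-\epsilon)D}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Lemma \ref{lem:flat}]
We may fix $r$, since the conclusion for $\eta/2$ and $N$ implies the conclusion for $\eta$ and any larger $N$. We may also assume that $\eta<1$. Let $d=s_r/\log b>0$ and $Q=b^l$. Choose $\epsilon>0$ so small that
\begin{equation}\label{eq:choice}
\frac{d-2\epsilon}{d+\epsilon}>\frac{1-\eta/2+2\epsilon}{1-\epsilon}.
\end{equation}
If $\#Z\le Q^{d-\epsilon}$, the trivial bound $(\#Z)^{2N}$ suffices as soon as $2N\epsilon\ge1$. So assume that $\#Z>Q^{d-\epsilon}$.

By \eqref{eq:tree} and \eqref{eq:fekete}, for $1\le\rho'\le\rho$, the part of $Z$ in any interval of length $\rho$ is covered by $C(\rho/\rho')^{d+\epsilon/2}$ intervals of length $\rho'$. Apply Theorem \ref{thm:inverse} with $D_0$ large in terms of this constant and $\epsilon$. Let $n$ be the least multiple of $D$ with $2^n\ge Q$, and let $\nu$ be the uniform measure on $Z\subset\ZZ/2^n\ZZ$. We claim that, for large $l$ and every probability measure $\mu$,
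\begin{equation}\label{eq:improve}
\|\mu\|_2^2\ge Q^{-1+\eta/2}\quad\Longrightarrow\quad\|\mu*\nu\|_2<2^{-\epsilon'n}\|\mu\|_2 .
\end{equation}

Suppose not, and take $X,Y$ as in the theorem. Let $k$ be the number of $t$ with $R''_t>1$. By the choice of $D_0$, we have $R''_t\le2^{(d+\epsilon)D}$ for all $t$. Hence
\[
2^{-\epsilon n}Q^{d-\epsilon}\le\#Y\le2^{(d+\epsilon)Dk}.
\]
On the other hand, (1) gives $\|\mu|_X\|_2^2\le2/\#X$. Hence
\[
2^{(1-\epsilon)Dk}\le\#X\le2^{1+2\epsilon n}Q^{1-\eta/2}.
\]
For large $l$, these two bounds on $Dk/n$ contradict \eqref{eq:choice}. This proves \eqref{eq:improve}.

Convolution with $\nu$ never increases the $\ell^2$ norm. So \eqref{eq:improve} gives $\|\nu^{*N}\|_2^2\le Q^{-1+\eta/2}$ for any fixed $N\ge2+1/\epsilon'$. Reduction modulo $2^n$ can only increase the $\ell^2$ norm of a nonnegative function. Therefore, for large $l$,
\[
\int_0^1|\widehat Z|^{2N}\le(\#Z)^{2N}\|\nu^{*N}\|_2^2\le e^{2Ns_rl+o(l)}Q^{-1+\eta/2}\le e^{2Ns_rl}b^{-(1-\eta)l}.\qedhere
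\]
\end{proof}

\end{document}
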